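\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}

\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cW{{\mathcal W}}
\def\fl{{\mathfrak l}}
\def\oT{\overline T}
\def\oP{\overline P}
\def\wT{\widetilde T}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\noindent{\bf Proof}\ \ }
\newcommand{\rf}{\smallskip\noindent}

\begin{document}
\title{Canonical pencils and elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

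\begin{abstract}
Surfaces of general type whose canonical image is a curve have been studied since Beauville's paper of 1979. We prove that, apart from finitely many families, every such surface is a cover of degree at most $6$ of an elliptic surface with the same canonical system. The bound $6$ is optimal. With the same proviso, a canonical map of degree at least $7$ is the Gauss map of a family of curves in abelian surfaces. Both results come from a new inequality for abelian varieties over the function field of a curve: the height of the abelian subvariety generated by a subspace of the Lie algebra is bounded linearly by the height of the subspace and the genus of the curve.
\end{abstract}

\maketitle

\sect{1. Introduction}

\para{1.1.} Let $X$ be a minimal complex surface of general type, with geometric genus $p_g$ and canonical map $\Phi_{K_X}$. Beauville [B] showed that if $\Phi_{K_X}$ is generically finite, its degree is at most $36$. This value is attained, by Yeung [Y] (with its corrigendum) and Rito [Ri]. Such large degrees need small $p_g$, and surfaces with bounded $p_g$ form finitely many families.

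The infinite series are less well understood. For large $p_g$ the degree is at most $8$ by Xiao [X2], and it is also possible that the canonical image is a curve. In the latter case $X$ is said to have a \emph{canonical pencil}.

\medskip
\noindent{\bf Problem} {\it Where do the surfaces with a canonical pencil and large $p_g$ come from? Where do those with large canonical degree and large $p_g$ come from?}

\medskip
For a canonical pencil with $p_g$ large, the fibres have genus at most $5$ by [B], and the base has genus at most $1$ by [X1]. Xiao conjectured that fibre genus $5$ does not occur. This was proved by Chen [C], with gaps filled by Benammar Ammar, Chen and Grieve [BCG]. Pignatelli [P] classified the canonical pencils with $K_X^2\leqslant4\chi(\cO_X)-8$, up to a bounded family. These results either bound invariants or treat a restricted range of them. Our first theorem gives the origin of all canonical pencils with large $p_g$.

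\begin{theo}
There is a constant $p_0$ with the following property. If $X$ has a canonical pencil and $p_g\geqslant p_0$, then there are an elliptic surface $Y$ with $p_g(Y)=p_g(X)$ and a dominant rational map $\pi:X\dashrightarrow Y$ of degree $n\leqslant6$. In particular $\Phi_{K_X}=\Phi_{K_Y}\circ\pi$.

For each $n$ with $2\leqslant n\leqslant6$ there are such surfaces $X$, with arbitrarily large $p_g$, for which $n$ is the least possible degree of $\pi$.
\end{theo}

Xiao's conjecture follows from this in a few lines, see {\bf 6.2}. The second theorem concerns generically finite canonical maps. For surveys and recent results on this case we refer to [MP] and [MPP].

\begin{theo}
There is a constant $p_1$ with the following property. Suppose that $\Phi_{K_X}$ has degree $d\geqslant7$ and that $p_g\geqslant p_1$. Then $X$ has a fibration whose relative Jacobian has an abelian surface $S$ as a quotient, such that $\Phi_{K_X}$ is birationally the fibrewise Gauss map of the fibres in $S$. The canonical image is not a cone.
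\end{theo}

Both theorems rest on a statement about arbitrary abelian varieties, which is the main result of this paper. Let $B$ be a smooth projective curve of genus $b$, and let $A$ be an abelian variety over $k=\bC(B)$. The Lie algebra $\fl_A$ of the N\'eron model is a vector bundle on $B$, dual to the Hodge bundle. A $k$-subspace $W\subset\Lie A$ extends uniquely to a subbundle $W_B\subset\fl_A$. We put
$$h(W)=-\deg W_B.$$
Thus $h(A):=h(\Lie A)$ is the Faltings height. Let $s(A)$ be the number of places of bad reduction, and let $A_W$ be the smallest abelian subvariety of $A$ whose Lie algebra contains $W$.

\begin{theo}
For every $g$ there is a constant $C(g)$ such that, for all $B$, all $A$ of dimension at most $g$ and all $W\subset\Lie A$,
$$h(A_W)+s(A_W)\leqslant C(g)\,\bigl(h(W)+b\bigr).$$
\end{theo}

The right hand side does not involve the singular fibres, unlike the Arakelov inequality. Fujita's semipositivity theorem [F] says that the quotients of the Hodge bundle have degree at least $0$. Theorem 3 says that a quotient of small degree always comes from an abelian subvariety of small height.

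\begin{coro}
Let $f:X\to B$ be a fibration of genus $g\geqslant2$ whose generic fibre has simple Jacobian over $k$. Then every nonzero quotient bundle $Q$ of $V=f_*\omega_{X/B}$ satisfies
$$\deg Q\geqslant\frac{\deg V}{C(g)}-b.$$
If moreover the generic fibre is not hyperelliptic and $\deg V>C(g)(b+2g)$, then $\Phi_{K_X}$ is birational.
\end{coro}

\para{1.2.} Here is the idea of the proof of Theorem 3. The pair $(A,W)$ defines a curve in a Grassmann bundle over the moduli space of abelian varieties. On this bundle $h(W)$ is measured by a class $\mu$ which is nef but in general not big. The curvature of $\mu$ vanishes only in directions along which $W$ is flat. The key observation is that the leaves of this null foliation stay away from the boundary, unless $W$ lies in a proper abelian subvariety. This forces a certain intersection number with the boundary to vanish. It follows that the number of singular fibres is at most a multiple of $h(W)$ plus an arbitrarily small multiple of $h(A)$, and the Arakelov inequality finishes the argument.

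For a canonical pencil, Theorem 3 splits off an elliptic curve of large height from the Jacobian. Its $n$-torsion is unramified outside a bounded number of places, and Szpiro's inequality then gives $n\leqslant6$.

\para{1.3.} Theorem 3 may be viewed as an analogue, for tangent vectors, of the Lang--Silverman conjecture over function fields, recently proved by Looper and Yap [LY]. We do not use their work. Deducing a height inequality from a semipositive form and a bigness criterion is a method familiar from the Betti form, see [DGH]. The intersection computation in {\bf 6.2} is the usual one for canonical pencils, cf. [S], [C]. The examples in \S7 use the genus two curves of Xiao [X3] and Frey--Kani [FK].

Two limitations should be stated. Our constants are not explicit, whereas [C] and [BCG] give explicit bounds for Xiao's conjecture. Also, Theorem 2 does not decide whether degree $7$ occurs for arbitrarily large $p_g$. By [MPP] it does not when the general canonical curve is smooth.

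\sect{2. Preliminaries}

\para{2.1.} Since the characteristic is zero, an isogeny over $k$ induces an isomorphism of the bundles $\fl_A$. It also preserves the places of bad reduction. By Poincar\'e reducibility, for an abelian subvariety $A'\subset A$ we get
$$\fl_A\cong\fl_{A'}\oplus\fl_{A/A'}.$$
In particular $h(W)$ is the same whether it is computed in $A$ or in $A_W$.

We say that $W$ is \emph{generating} if $A_W=A$. This property is unchanged by finite extensions of $k$, because the smallest abelian subvariety over $\overline k$ whose Lie algebra contains $W$ is Galois invariant.

If $f:X\to B$ is a fibration of positive genus and $J$ is the Jacobian of its generic fibre, then $f_*\omega_{X/B}=\fl_J^\vee$, see [LLR], Theorem 3.1. This bundle is nef.

\para{2.2.} Fix $1\leqslant r\leqslant g$ and let $\Gamma=Sp_{2g}(\bZ/3)$. Let $\cM$ be the fine moduli space of principally polarized abelian varieties of dimension $g$ with level $3$ structure, and let $\cA$ be the universal family. Let $\overline\cM$ be a smooth projective toroidal compactification. The family $\cA$ extends to a semi-abelian scheme over $\overline\cM$, see [FC], and we denote its Lie algebra by $\fl$.

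Let $\oP\to\overline\cM$ be the Grassmann bundle of $r$-planes in $\fl$, let $P$ be its part over $\cM$, and let $\cW$ be the tautological subbundle. Put
$$\lambda=-c_1(\fl),\qquad\mu=-c_1(\cW).$$
Both classes are nef, because $\fl^\vee$ is nef ([Ka], Theorem 5). The group $\Gamma$ acts compatibly on $P$, $\cA$ and $\cW$. If $\gamma\neq1$ fixes $t\in P$, then $\gamma$ acts nontrivially on $\cA_t$, as one sees on the $3$-torsion.

Now let $A$ be principally polarized of dimension $g$ over $k$, and let $\dim W=r$. The $3$-torsion of $A$ defines a Galois cover $\rho:B'\to B$ with group $G\subset\Gamma$, over which $A$ is semistable. We obtain a morphism $\varphi:B'\to\oP$, which is $G$-equivariant over $P$. The pull-backs $\varphi^*\fl$ and $\varphi^*\cW$ are the bundles attached to $A$ and $W$ over $B'$.

For a class $\eta$ we write $\eta\cdot B'=\deg\varphi^*\eta$. Let $u$ be the number of points of $B'$ at which the inertia group acts nontrivially on the fibre of $\varphi^*\cW$.

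\begin{lemm}
With $s=s(A)$, we have
\begin{align}
\mu\cdot B'+u&\leqslant|G|\,h(W),\\
\lambda\cdot B'&\leqslant\tfrac g2\,|G|\,(2b+s),\\
h(A)&\leqslant gb+\tfrac{3g}2\,s.
\end{align}
\end{lemm}

\pf By [E], Theorem 4.2, we have $\fl_A=(\rho_*\varphi^*\fl)^G$, and hence $W_B=(\rho_*\varphi^*\cW)^G$. At a point with inertia group of order $e$ and local parameter $z$, diagonalize the action of inertia. The cokernel of $\rho^*W_B\to\varphi^*\cW$ is then $\bigoplus_i\cO/(z^{a_i})$ with $0\leqslant a_i<e$. All the $a_i$ vanish exactly when inertia acts trivially on the fibre. This gives (1).

The cover $\rho$ is unramified at the good places. So the same computation for $\fl_A$ gives $|G|h(A)\leqslant\lambda\cdot B'+g|G|s$.

The Arakelov inequality ([D2], Lemme 3.2) bounds $\lambda\cdot B'$ by $\frac g2\max(0,2b'-2+s')$. Here $b'$ is the genus of $B'$ and $s'$ is the number of points above the bad places. As $2b'-2+s'=|G|(2b-2+s)$, we get (2), and then (3). \qed

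\para{2.3.} Let $\oT\to\oP$ be a morphism from a smooth projective variety. Assume that the preimage $U$ of $P$ is the complement of a simple normal crossing divisor. On $U$ the spaces $H=H_1(\cA_t,\bQ)$ form a variation of Hodge structure with unipotent local monodromy. Denote its connection by $\nabla$ and its polarization by $\psi$. We identify $\Lie\cA_t$ with $H^{-1,0}_t\subset H_\bC$. In a local flat trivialization we get a real analytic map
$$\kappa:t\longmapsto\cW_t\in Gr(r,H_\bC).$$

Let $\theta$ be the Chern form of $\det\cW^\vee$ for the Hodge metric. Let $w_1,\dots,w_r$ be a local orthonormal frame of $\cW$, and let $\xi$ be a tangent vector of type $(1,0)$. Up to a positive constant, the Hermitian form attached to $\theta$ takes on $\xi$ the value
$$\sum_j\Bigl(\|(\nabla_\xi w_j)^\perp\|^2+\|(\nabla_{\overline\xi}\,w_j)^\perp\|^2\Bigr),$$
where $\perp$ is the projection to the orthogonal complement of $\cW$ in $H_\bC$. Indeed, the first term is the second fundamental form of $\cW$ in $H^{-1,0}$, and the second is Griffiths' curvature term for $H^{-1,0}$. Hence
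\begin{equation}
\theta\geqslant0,\qquad\text{and}\qquad d\kappa=0\ \text{ on }\ \ker\theta.
\end{equation}

We use a theorem of Koll\'ar on Chern forms of subquotients of Hodge bundles ([Ko], Theorem 5.20; see also [Ra], Theorem 5.4). In our case it says that each $\theta^j$ has finite mass on $U$, and that
\begin{equation}
\int_U\theta^j\wedge\eta=\mu^j\cdot[\eta]
\end{equation}
for every smooth closed form $\eta$ on $\oT$ of complementary degree.

\sect{3. Description of the parameter spaces}

\para{3.1.} Fix an irreducible closed subvariety $T\subset P$, of dimension $\tau$. Let $\Gamma_T\subset\Gamma$ be its stabilizer, and let $T_1\to T$ be a $\Gamma_T$-equivariant resolution of singularities. We call $T$ \emph{degenerate} if, over $T_1$, the bundle $\cW$ lies in the Lie algebra of a proper abelian subscheme of $\cA$.

Let $\wT$ be the universal cover of $T_1$, and trivialize $H$ on it. Let $\Pi$ be the group of pairs consisting of an element of $\Gamma_T$ and a lift of its action to $\wT$. It contains $\pi_1(T_1)$ as a normal subgroup of finite index. It acts on $H$, and $\delta(\cW_t)=\cW_{\delta t}$ for $\delta\in\Pi$.

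\begin{lemm}
Suppose that $\delta\in\Pi$ acts nontrivially on $H$, but fixes $\cW_t$ pointwise for all $t$ in a nonempty open subset of $\wT$. Then $T$ is degenerate.
\end{lemm}

\pf By analytic continuation, $\delta$ fixes $\cW_t$ pointwise for every $t\in\wT$. The same is then true for its conjugates. Let $\Lambda$ be the normal subgroup of $\Pi$ generated by $\delta$. We have $\cW_t\subset H^\Lambda\otimes\bC$ for all $t$, and $H^\Lambda\neq H$.

By [D1], 4.2.6, $H$ is semisimple under $\pi_1(T_1)$, and hence under $\Pi$. As $\Lambda$ is normal, $H^\Lambda$ is a sum of isotypic components. It is therefore the image of a central idempotent $p$ of $R=\End_\Pi(H)$.

By the theorem of the fixed part ([D1], 4.1.2), the endomorphisms commuting with $\pi_1(T_1)$ form a Hodge substructure of $\End(H)$ which does not depend on $t$. The group $\Gamma_T$ preserves this Hodge structure, so $R$ is a Hodge substructure too. The circle defining the Hodge structure acts on $R\otimes\bR$ by algebra automorphisms. Being connected, it fixes each of the finitely many central idempotents. So $p$ has type $(0,0)$.

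By [D1], 4.4.3, a multiple of $p$ is an endomorphism of $\cA$ over $T_1$. Its image is the required abelian subscheme. \qed

\para{3.2.} In the rest of \S3 and in \S4 we assume that $T$ is not degenerate. For $1\neq\gamma\in\Gamma_T$, put
$$Z_\gamma=\{t\in T_1:\ \gamma t=t,\ \gamma\text{ acts trivially on }\cW_t\},\qquad Z=\bigcup_\gamma Z_\gamma.$$
These sets are Zariski closed. Lemma 2, applied to the pair $(\gamma,\mathrm{id})$, shows that $Z_\gamma\neq T_1$.

Choose a smooth projective variety $\oT$, with a birational morphism to the closure of $T$ in $\oP$, which has the following properties. The preimage $U$ of $P$ maps to $T_1$. The complement $\Delta=\oT\setminus U$ is a divisor. The union of $\Delta$ and the preimage of $Z$ is a simple normal crossing divisor $D$.

Fix an ample class $\alpha$ on $\oT$ and a K\"ahler form $\omega$ representing it. Let $\nu$ be the maximal rank of $\theta$ on $U$, as a Hermitian form. By (4) and (5),
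\begin{equation}
\mu^\nu\alpha^{\tau-\nu}>0,\qquad\mu^j\alpha^{\tau-j}=0\quad\text{for }\nu<j\leqslant\tau.
\end{equation}

\sect{4. Intersection with the bad locus}

\para{4.1.} Assume that $\nu<\tau$. We show that $\mu^\nu\alpha^{\tau-1-\nu}\cdot D=0$, beginning with the components of $D$ which come from automorphisms.

\begin{lemm}
If $D_0$ is a component of $D$ which meets $U$, then $\mu^\nu\alpha^{\tau-1-\nu}\cdot D_0=0$.
\end{lemm}

\pf Suppose not. Applying (5) to $D_0$, we find a point $y\in D_0\cap U$ at which $\theta|_{D_0}$ has rank $\nu$. Near $y$ the closed form $\theta$ then has constant rank $\nu$, so its kernel defines a smooth foliation. The map $T_yD_0\to T_yU/\ker\theta$ is onto. Hence the local leaves through $D_0$ fill a neighbourhood of $y$. By (4), $\kappa$ is constant on each leaf.

The irreducible variety $D_0\cap U$ maps into a single $Z_\gamma$. Let $\delta\in\Pi$ be the lift of $\gamma$ which fixes a point of $\wT$ above the image of $y$. Then $\delta$ acts nontrivially on $H$. It fixes $\cW_t$ pointwise for $t\in D_0$ near $y$, and therefore for all $t\in U$ near $y$. By Lemma 2, $T$ is degenerate, a contradiction. \qed

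\para{4.2.} The components at infinity need a different argument.

\begin{lemm}
If $D_0$ is a component of $\Delta$, then $\mu^\nu\alpha^{\tau-1-\nu}\cdot D_0=0$.
\end{lemm}

\pf Cover $D_0$ by finitely many coordinate polydiscs in which $D_0=\{z_1=0\}$ and $\Delta$ is a union of coordinate hyperplanes. The local fundamental groups are abelian. So in each polydisc the logarithm of the monodromy around $D_0$ is a flat endomorphism of $H$. These endomorphisms agree near $D_0$. They define a flat endomorphism $N$ on $\Omega\cap U$, for some open neighbourhood $\Omega$ of $D_0$ in $\oT$.

Since $D_0$ maps to the boundary of $\overline\cM$, we have $N\neq0$. The monodromy pairing $\psi(Nx,y)$ is symmetric and semidefinite on $H_\bR$, with kernel $\ker N$. Choose the sign of $\psi$ so that it is semipositive. On $\Omega\cap U$ define
$$m(t)=\sum_{j=1}^r\psi(Nw_j,\overline w_j)\geqslant0,$$
where $w_1,\dots,w_r$ is an orthonormal basis of $\cW_t$. This smooth function has three properties.

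\smallskip
\noindent(i) {\it $dm\wedge\theta^\nu=0$.} The Hodge metric on $\cW_t$ is the restriction of the flat form $\pm i\psi(w,\overline w)$. So locally $m$ is a function of $\kappa(t)$, and $dm$ vanishes on $\ker\theta$ by (4). Where $\theta$ has rank $\nu$, the form $\theta^\nu$ generates the top exterior power of the annihilator of $\ker\theta$. Elsewhere $\theta^\nu=0$.

\smallskip
\noindent(ii) {\it $m>0$ almost everywhere.} We have $m(t)=0$ exactly when $N\cW_t=0$. By Lemma 2, applied to the loop around $D_0$, this does not hold on any open set. As $m$ is real analytic, its zero set has measure zero.

\smallskip
\noindent(iii) {\it $m(t)\to0$ uniformly as $t\to D_0$.} Restrict the period map to the punctured discs in the $z_1$ direction. By the Schwarz lemma, $\exp N$ moves the period point of $t$ in Siegel space by a distance $O(1/\log|z_1|^{-1})$, uniformly in the other coordinates. Conjugate so that the period point becomes a fixed base point. Then $\exp N$ becomes a unipotent element approaching the compact stabilizer of that point. The only unipotent element of this stabilizer is $1$. Hence the Hodge norm of $N$ at $t$ tends to $0$ uniformly, and so does $m$.

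\smallskip
Put $\Theta=\theta^\nu\wedge\omega^{\tau-1-\nu}$. Take a smooth function $\chi:\bR\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $\epsilon>0$ put
$$\Theta_\epsilon=\chi(m/\epsilon)\,\Theta\quad\text{on }\Omega\cap U.$$
This form is positive and has finite mass, and it is closed by (i). By the Skoda--El Mir theorem ([De], III.2.3), its extension by zero is a closed current on $\Omega$. By (iii), it vanishes in a neighbourhood of $D_0$.

Give $\cO(D_0)$ a smooth metric in which the canonical section $\sigma$ has norm $1$ outside a compact subset of $\Omega$. The Chern form $\beta$ of this metric is supported in $\Omega$, and $\beta=-dd^c\log\|\sigma\|^2$ away from $D_0$. Near the support of $\Theta_\epsilon$, the function $\log\|\sigma\|^2$ agrees with a smooth function of compact support in $\Omega$. Therefore
$$\int\Theta_\epsilon\wedge\beta=0.$$
Let $\epsilon\to0$. By (ii) and dominated convergence, $\int_U\Theta\wedge\beta=0$. By (5), this integral is the intersection number in question. \qed

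\para{4.3.} We now allow any $\nu\leqslant\tau$, with $\tau\geqslant1$.

\begin{lemm}
For every integer $j\geqslant1$ there is $c>0$ such that $c\mu+\alpha-jD$ is big.
\end{lemm}

\pf If $\nu=\tau$, then $\mu$ is big and there is nothing to prove. Let $\nu<\tau$. Write $D_1,\dots,D_l$ for the components of $D$. Choose $a_0$ such that $a_0\alpha$ and all $a_0\alpha+D_i$ are base point free, and put $a=jla_0$. For a positive integer $c$, let $L=c\mu+\alpha$, which is ample.

Pass from $qL$ to $q(L-jD)$ by subtracting one component at a time. At each step we lose at most $h^0(D_i,qL-D')$ sections, where $0\leqslant D'\leqslant qjD$. Since $qa\alpha+D'$ is base point free, this number is at most $h^0(D_i,q(L+a\alpha))$. Each $D_i$ is subtracted $qj$ times. Letting $q\to\infty$, we get
$$\vol(L-jD)\geqslant L^\tau-\tau j\,(L+a\alpha)^{\tau-1}\cdot D.$$

By (6), $L^\tau$ is a polynomial in $c$ of degree $\nu$ with positive leading coefficient. In the last term, the coefficient of $c^i$ is a multiple of $\mu^i\alpha^{\tau-1-i}\cdot D$. This vanishes for $i=\nu$ by Lemmas 3 and 4. It vanishes for $i>\nu$ by (6), because a multiple of $\alpha$ minus $D$ is ample. So the volume is positive for large $c$. \qed

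\sect{5. The height inequality}

\para{5.1.} We return to the pairs $(A,W)$ of {\bf 2.2}.

\begin{prop}
For every irreducible closed $T\subset P$ there are a proper closed subset $T'\subset T$ and a constant $C_T$ with the following property. If $W$ is generating and $\varphi$ maps the generic point of $B'$ into $T\setminus T'$, then
$$s(A)\leqslant C_T\,h(W)+2b.$$
\end{prop}

\pf We include in $T'$ the locus over which $T_1\to T$ is not an isomorphism. Then $\varphi$ lifts to $T_1$ on $\varphi^{-1}(P)$. If $T$ is degenerate, no such $W$ is generating, and we are done. So assume that $T$ is not degenerate.

We also include in $T'$ the sets $T\cap\gamma T$ for $\gamma\notin\Gamma_T$, the image of $D\cap U$, and the locus over which $U\to T$ is not an isomorphism. As $\varphi$ is $G$-equivariant, it follows that $G\subset\Gamma_T$ and that the lift to $T_1$ is $G$-equivariant. Moreover $\varphi$ lifts to $\oT$, with image not contained in $D$.

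Let $x'\in B'$ lie above a bad place of $A$. Then either $\varphi(x')\in\Delta$, or the inertia group at $x'$ is nontrivial. In the second case, suppose that $\varphi(x')\in U$ and that inertia acts trivially on the fibre of $\varphi^*\cW$. Then $x'$ maps into $Z$, so $\varphi(x')\in D$. Altogether,
\begin{equation}
s(A)\leqslant D\cdot B'+u.
\end{equation}
If $\tau=0$, then $D$ is empty and (1) finishes the proof. Assume $\tau\geqslant1$.

The class $\lambda$ is pulled back from an ample class on the Satake compactification of $\cM$, and $\mu$ is relatively ample for $P\to\cM$. So $a\lambda+\mu$ is big on $\oT$ for large $a$. As $\mu$ is nef, $\lambda+\mu$ is big as well. Choose $c_0>0$ such that $c_0(\lambda+\mu)-\alpha$ is big. Next fix an integer $j\geqslant c_0g|\Gamma|$, and take $c$ from Lemma 5. Then
$$(c+c_0)\mu+c_0\lambda-jD$$
is big. Represent it by an effective $\bR$-divisor, and add the image of its support to $T'$. We obtain
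$$D\cdot B'\leqslant\frac{c+c_0}j\,\mu\cdot B'+\frac{c_0}j\,\lambda\cdot B'.$$
Together with (7), (1) and (2), this gives
$$s(A)\leqslant\Bigl(\frac{c+c_0}j+1\Bigr)|\Gamma|\,h(W)+\frac12\bigl(2b+s(A)\bigr).$$
The proposition follows. \qed

\para{5.2. Proof of Theorem 3} Apply Proposition 1 to $P$, then to the components of the exceptional subset, and so on. The process stops after finitely many steps. Using (3), and letting $r$ vary, we get the theorem for principally polarized $A$ and generating $W$.

In general, by {\bf 2.1} we may replace $A$ by $A_W$. By Zarhin's trick [Z], $A^8$ is isogenous over $k$ to a principally polarized abelian variety. The subspace $W^{\oplus8}$ generates $A^8$. Both heights are multiplied by $8$, and the bad places are unchanged. So the general case follows from the first. \qed

\para{5.3. Proof of Corollary 1} The generic fibre $W$ of $Q^\vee$ generates the simple Jacobian $J$, and $h(W)=\deg Q$, $h(J)=\deg V$. This gives the inequality.

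If $\deg V>C(g)(b+2g)$, every quotient of $V$ has slope greater than $2$. By Serre duality, $H^1(V\otimes K_B(-x-y))=0$ for all $x,y\in B$. So for two general fibres $F_x$ and $F_y$, the space $H^0(K_X)$ surjects onto $H^0(K_{F_x})\oplus H^0(K_{F_y})$. Thus $\Phi_{K_X}$ separates general fibres and embeds each of them. \qed

\sect{6. Elliptic quotients}

\para{6.1.} The geometric applications go through the following statement.

\begin{prop}
For every integer $c\geqslant2$ there is $\ell(c)$ with the following property. Let $X$ be a minimal surface of general type, and let $f:X\to B$ be a fibration of genus $g$. Let $L$ be a line subbundle of $V=f_*\omega_{X/B}$. Assume that $g$, $b$ and $\deg(V/L)$ are at most $c$, and that $\deg L\geqslant\ell(c)$. Then:

\noindent(a) There are an elliptic fibration $f_Y:Y\to B$ and a dominant rational map $\pi:X\dashrightarrow Y$ over $B$ of degree $n\leqslant6$, such that $\pi^*$ identifies $f_{Y*}\omega_{Y/B}$ with $L$.

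\noindent(b) $g\leqslant4$.
\end{prop}

\noindent{\bf Proof of (a)}\ \ Let $F$ be the generic fibre and $J$ its Jacobian. Put $\ell=\deg L$. Let $W\subset\Lie J$ be the generic fibre of $(V/L)^\vee$, and put $A=J_W$. By Theorem 3,
$$h(A)+s(A)\leqslant c_1:=2c\,C(c).$$
Since $h(J)=\deg V\geqslant\ell$, we have $A\neq J$ once $\ell>c_1$. As $W$ has codimension one, $\Lie A=W$. So $E=J/A$ is an elliptic curve, and by {\bf 2.1} its Hodge bundle is $L$.

The quotient $\Pic^1(F)/A$ is a curve of genus one with Jacobian $E$. Let $Y$ be its relatively minimal model, and let $\pi$ be induced by $F\to\Pic^1(F)$. By {\bf 2.1}, $\pi^*f_{Y*}\omega_{Y/B}=L$. It remains to bound $n=\deg\pi$.

The map $\pi_*:J\to E$ has connected kernel $A$, so its dual $\pi^*:E\to J$ is injective. Since $\pi_*\pi^*=n$, we have
\begin{equation}
\pi^*E\cap A=\pi^*(E[n]).
\end{equation}
Thus $E[n]$ is unramified wherever $A$ has good reduction.

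Suppose that $n\geqslant7$. Let $s_1$ be the number of places which are bad for $E$ and good for $A$. At such a place the local monodromy of $E$ is congruent to $1$ modulo $n$. By Kodaira's list, the fibre of the Jacobian elliptic surface has type $I_e$ with $n\mid e$. The Euler numbers of all singular fibres add up to $12\ell$, so
$$ns_1\leqslant12\ell.$$
On the other hand, Szpiro's inequality says that $2\ell\leqslant2b-2+\mathfrak f$, where $\mathfrak f$ counts multiplicative fibres once and additive fibres twice. (It follows from the Shioda--Tate formula and $h^{1,1}=10\ell+2b$.) Here $\mathfrak f\leqslant s_1+2s(A)$. Hence
$$2\ell\leqslant\tfrac{12}7\,\ell+2c+2c_1,$$
that is, $\ell\leqslant7(c+c_1)$. So $n\leqslant6$ for larger $\ell$. \qed

\para{6.2. Proof of (b)} Write $K_f=K_{X/B}$, which is nef. The inclusion $L\subset V$ gives $K_f\sim f^*L+R$ with $R$ effective. Let $\sum m_iR_i$ be the horizontal part of $R$, and let $d_i$ be the degree of $R_i$ over $B$. On $F$ this divisor is the ramification divisor of $\pi$. So $\sum m_id_i=2g-2$ and $m_i+1\leqslant n\leqslant6$.

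By adjunction and the Hurwitz formula, $K_f\cdot R_i+R_i^2\geqslant0$. Therefore
$$K_f\cdot R_i\geqslant\ell d_i+m_iR_i^2\geqslant\ell d_i-m_iK_f\cdot R_i,$$
and $K_f\cdot R_i\geqslant\ell d_i/6$. It follows that
$$K_f^2\geqslant(2g-2)\ell+\sum m_iK_f\cdot R_i\geqslant\tfrac76(2g-2)\ell.$$
The Miyaoka--Yau inequality $K_X^2\leqslant9\chi(\cO_X)$ reads
$$K_f^2\leqslant9\deg V+(g-1)(b-1)\leqslant9\ell+9c+c^2.$$
If $g\geqslant5$, then $\frac76(2g-2)\geqslant\frac{28}3>9$, and $\ell$ is bounded in terms of $c$. \qed

\sect{7. Examples}

\para{7.1.} Fix $n$ with $2\leqslant n\leqslant6$. There is a curve $B$ of genus one and a non-isotrivial elliptic curve $E$ over $\bC(B)$ with $E[n]$ constant. For $n=6$, take the universal curve over the modular curve $X(6)$, which has genus one. For $n=3,4,5$, pull back the universal curve over $X(n)\cong P^1$ to a double cover of genus one. For $n=2$, do the same with the Legendre family. Pulling back by isogenies of $B$, we can make $h(E)$ arbitrarily large.

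Let $E_0$ be a constant elliptic curve. Choose an isomorphism $E[n]\cong E_0[n]$ which inverts the Weil pairing, and let $J$ be the quotient of $E\times E_0$ by its graph. Then $J$ is principally polarized, see [FK]. The curves $E$ and $E_0$ are not isogenous, so they are the only elliptic subgroups of $J$, even over $\overline k$. Both have degree $n>1$ for the polarization. Hence $J$ is not a polarized product, and it is the Jacobian of a genus two curve over $\bC(B)$.

Twist this curve by its hyperelliptic involution along a connected \'etale double cover of $B$. Let $f:X\to B$ be the relatively minimal model of the twist. It is a non-isotrivial genus two fibration over an elliptic curve, so $X$ is minimal of general type. By {\bf 2.1},
$$f_*\omega_X=L\oplus\eta,$$
where $\deg L=h(E)$ and $\eta$ is a nontrivial line bundle of order two. Since $H^0(\eta)=0$, we have $p_g=h(E)$, and $X$ has a canonical pencil. By (8), the map $\pi$ constructed in {\bf 6.1} has degree $n$.

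\para{7.2.} Let $\pi':X\dashrightarrow Y'$ be any dominant map to an elliptic surface with $p_g(Y')=p_g(X)$. Then $\Phi_{K_X}=\Phi_{K_{Y'}}\circ\pi'$, so a general fibre $F$ of $f$ maps onto an elliptic fibre $F'$ of $Y'$. The holomorphic form on $F'$ pulls back to a generator of the fibre of $L$. So the induced map from the Jacobian of $F$ to that of $F'$ kills $E_0$, and $F\to F'$ factors through $\pi$. Therefore $n$ divides $\deg\pi'$.

\sect{8. Conclusion of proof}

\para{8.1. Proof of Theorem 1} Let $p_g$ be large. By [B], Proposition 2.1, and [X1], the canonical pencil is a fibration $f:X\to B$ with $2\leqslant g\leqslant5$ and $b\leqslant1$. Put $V=f_*\omega_{X/B}$. The space $H^0(K_X)=H^0(V\otimes K_B)$ generates a subsheaf of rank one. Let $L\otimes K_B$ be its saturation. Then $h^0(L\otimes K_B)=p_g$, so $\deg L\geqslant p_g$ and $H^1(L\otimes K_B)=0$.

It follows that $H^0((V/L)\otimes K_B)=0$. By Riemann--Roch, $\deg(V/L)\leqslant g-1$. So Proposition 2 applies with $c=5$. It gives $\pi:X\dashrightarrow Y$ of degree at most $6$, and $\pi^*$ identifies $H^0(K_Y)=H^0(L\otimes K_B)$ with $H^0(K_X)$. Part (b) of the proposition recovers Xiao's conjecture. The last statement of the theorem was proved in \S7. \qed

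\para{8.2. Proof of Theorem 2} Let $\Sigma\subset P^{p_g-1}$ be the canonical image, and let $p_g$ be large. We have
$$\deg\Sigma\leqslant K_X^2/d\leqslant\tfrac97(p_g+1)<\tfrac43(p_g-3).$$
By [X2], Lemma 1, or [Re], a nondegenerate surface in $P^{p_g-1}$ satisfying this inequality is ruled by lines, provided $p_g\neq10$. The ruling induces a pencil on $X$ with irreducible general member $F$.

Each general member imposes two conditions on $H^0(K_X)$. So some canonical divisor contains $a=\lfloor(p_g-1)/2\rfloor$ members, and
$$9(p_g+1)\geqslant K_X^2\geqslant aK_X\cdot F\geqslant a^2F^2.$$
Hence $F^2=0$ and $K_X\cdot F<20$. The pencil is thus a fibration $f:X\to B$ of genus $g\leqslant10$.

Put $V=f_*\omega_{X/B}$. Let $\cE'\subset V\otimes K_B$ be the rank two subsheaf generated by the global sections, and let $\cE\otimes K_B$ be its saturation. The canonical map factors as $X\dashrightarrow P(\cE')\to\Sigma$. The first map has degree at most $2g-2$. Let $d'$ be the degree of the second.

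Since $V$ is nef, $\deg\cE'\leqslant\deg V+4(b-1)$. By Riemann--Roch, $p_g\geqslant\deg V+g(b-1)$. As $\deg\Sigma\geqslant p_g-2$, we get
\begin{equation}
d'(p_g-2)\leqslant\deg\cE'\leqslant p_g-(g-4)(b-1).
\end{equation}
The right hand side is at most $2p_g$ if $g=2$, at most $\frac43p_g$ if $g=3$, and at most $p_g+6$ if $g\geqslant4$. So $d'\leqslant2$, and $d'=1$ unless $g=2$. Since $d\geqslant7$, we conclude that $d'=1$ and $g\geqslant5$. The same inequalities now give
$$b\leqslant3,\qquad\deg(V/\cE)\leqslant2-(g-4)(b-1)\leqslant8,$$
and show that $\deg V-p_g$ is bounded above and below.

Let $J$ be the Jacobian of the generic fibre, and let $W$ be the generic fibre of $(V/\cE)^\vee$. By Theorem 3, the height of $A=J_W$ is bounded by an absolute constant. So $A\neq J$, and $A$ has codimension $1$ or $2$. In codimension $1$, Proposition 2 applies to the Hodge bundle of $J/A$ and gives $g\leqslant4$, which is false. Hence $S=J/A$ is an abelian surface, with Hodge bundle $\cE$. The map $X\dashrightarrow P(\cE)$ is the fibrewise Gauss map in $S$, and $P(\cE)\dashrightarrow\Sigma$ is birational because $d'=1$.

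Finally, suppose that $\Sigma$ is a cone. The hyperplanes through the vertex generate a subsheaf of rank one in $V\otimes K_B$. Its saturation $L\otimes K_B$ has at least $p_g-1$ sections, so $\deg(V/L)$ is bounded by an absolute constant. Proposition 2 gives $g\leqslant4$ again, a contradiction. \qed

\bigskip
\noindent{\bf References}

\rf [B] Beauville, A., L'application canonique pour les surfaces de type g\'en\'eral, Invent. Math. 55 (1979), 121--140.

\rf [BCG] Benammar Ammar, H., Chen, X., Grieve, N., Trigonal canonically fibered surfaces, arXiv:2506.01526.

\rf [C] Chen, X., Xiao's conjecture on canonically fibered surfaces, arXiv:1405.5236.

\rf [D1] Deligne, P., Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971), 5--57.

\rf [D2] Deligne, P., Un th\'eor\`eme de finitude pour la monodromie, Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\rf [De] Demailly, J.-P., Complex analytic and differential geometry, online book, 2012.

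\rf [DGH] Dimitrov, V., Gao, Z., Habegger, P., Uniformity in Mordell--Lang for curves, Ann. of Math. 194 (2021), 237--298.

\rf [E] Edixhoven, B., N\'eron models and tame ramification, Compositio Math. 81 (1992), 291--306.

\rf [FC] Faltings, G., Chai, C.-L., Degeneration of abelian varieties, Springer, 1990.

\rf [FK] Frey, G., Kani, E., Curves of genus 2 covering elliptic curves and an arithmetical application, Arithmetic algebraic geometry, Progr. Math. 89, Birkh\"auser, 1991, 153--176.

\rf [F] Fujita, T., On K\"ahler fiber spaces over curves, J. Math. Soc. Japan 30 (1978), 779--794.

\rf [Ka] Kawamata, Y., Characterization of abelian varieties, Compositio Math. 43 (1981), 253--276.

\rf [Ko] Koll\'ar, J., Subadditivity of the Kodaira dimension: fibers of general type, Adv. Stud. Pure Math. 10 (1987), 361--398.

\rf [LLR] Liu, Q., Lorenzini, D., Raynaud, M., N\'eron models, Lie algebras, and reduction of curves of genus one, Invent. Math. 157 (2004), 455--518.

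\rf [LY] Looper, N., Yap, J. W., Uniform boundedness of small points on abelian varieties over function fields, arXiv:2603.23396.

\rf [MP] Mendes Lopes, M., Pardini, R., On the degree of the canonical map of a surface of general type, arXiv:2103.01912.

\rf [MPP] Mendes Lopes, M., Pardini, R., Pignatelli, R., Surfaces with canonical map of odd degree, arXiv:2604.09216.

\rf [P] Pignatelli, R., On surfaces with a canonical pencil, Math. Z. 270 (2012), 403--422.

\rf [Ra] Rapion, \'E., Isotriviality of families of curves parametrized by $\mathcal A_g(n)$, arXiv:2505.03699.

\rf [Re] Reid, M., Surfaces of small degree, Math. Ann. 275 (1986), 71--80.

\rf [Ri] Rito, C., Surfaces with canonical map of maximum degree, J. Algebraic Geom. 31 (2022), 127--135.

\rf [S] Sun, X., On canonical fibrations of algebraic surfaces, Manuscripta Math. 83 (1994), 161--169.

\rf [X1] Xiao, G., L'irr\'egularit\'e des surfaces de type g\'en\'eral dont le syst\`eme canonique est compos\'e d'un pinceau, Compositio Math. 56 (1985), 251--257.

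\rf [X2] Xiao, G., Algebraic surfaces with high canonical degree, Math. Ann. 274 (1986), 473--483.

\rf [X3] Xiao, G., Surfaces fibr\'ees en courbes de genre deux, Lecture Notes in Math. 1137, Springer, 1985.

\rf [Y] Yeung, S.-K., A surface of maximal canonical degree, Math. Ann. 368 (2017), 1171--1189, and Corrigendum.

\rf [Z] Zarhin, Yu. G., A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction, Invent. Math. 79 (1985), 309--321.

\end{document}
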